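\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{conv}[subsubsection]{Convention}
\newtheorem*{conv*}{Convention}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\sG}{\mathsf G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
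\newcommand{\fc}{\mathfrak c}
\newcommand{\tB}{\widetilde B}
\newcommand{\tC}{\widetilde C}
\newcommand{\tX}{\widetilde X}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[The logarithmic correspondence]{Cycles on degenerate threefolds and the logarithmic Gromov--Witten/pairs correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth projective threefold and $\partial Y$ a simple normal crossings divisor on it. Curves with prescribed tangency to $\partial Y$ can be counted as stable maps or as stable pairs, and in both cases one needs expansions of $Y$ to get a proper moduli space. For smooth $\partial Y$ the two theories are due to Li \cite{Li1,Li2} and Li--Wu \cite{LW}; Abramovich and Fantechi \cite{AF} gave another proof of properness for maps. The conjecture of \cite{MNOP,PT} says that they are equivalent. Maulik and Ranganathan \cite{MR1,MR2} extended the theories and the conjecture to arbitrary $\partial Y$. We prove the extended conjecture.

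\begin{theorem*}
Let $(Y,\partial Y)$ be any such pair, $\beta$ a nonzero curve class, and $d_\beta=\int_\beta c_1(T_Y)$. Let $\mu$ be a tangency profile, $\delta$ a cohomology class on any logarithmic blow-up of its evaluation space, and $\gamma=\prod\tau_0(\gamma_i)$ with $\gamma_i\in H^*(Y)$. Then the stable pairs series is a rational function of $q$, and under $-q=e^{iu}$
\[
(-q)^{-d_\beta/2}\,\mathsf Z_{\mathsf P}(Y|\partial Y;\gamma\,|\,\mu,\delta)_\beta
=(-iu)^{d_\beta+\ell(\mu)-|\mu|}\,\mathsf Z'_{\mathsf{GW}}(Y|\partial Y;\gamma\,|\,\mu,\delta)_\beta .
\]
\end{theorem*}

This follows from Theorem \ref{main}, which identifies the two virtual classes themselves in the Chow groups of the space of cycles, for arbitrary families of possibly degenerate threefolds. That theorem also covers normal crossings degenerations. Descendent insertions are not treated.

The correspondence was proved for local curves in \cite{BP,OP}, for toric threefolds in \cite{MOOP}, and for many complete intersections and smooth pairs in \cite{PP}. The closest results are those of Pardon \cite{Pardon}, for families without boundary in which $-K$ is nef, and of Maulik--Ranganathan \cite{MR3}, for toric pairs. The idea of comparing the theories on the space of cycles, in all families at once, is Pardon's. His proof, modeled on \cite{IP}, rests on a dimension count which fails for multiple covers of curves of negative anticanonical degree.

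We argue instead by induction on the largest multiplicity of a point on the cycle. The difference of the two classes is then supported on the locus of worst cycles. We degenerate the threefold so that the worst points move to new components carrying a $\GG_m$-action, while the cycle becomes no worse. Localization recovers the difference from these components, where the curves are positive or can be made so. This use of an Euler class is that of Atiyah and Bott \cite{AB}. Moving bad points to new components goes back to \cite{KKO}, and our weights are chosen as in resolution by weighted blow-ups \cite{ATW}.

\begin{conv*}
We work over $\CC$, and Chow groups $A_*$ have complex coefficients. Spaces of cycles carry their seminormal structure, so a continuous map from such a space with algebraic graph is a morphism. Local arguments may use analytic coordinates.
\end{conv*}

\section{Cycles on degenerate threefolds}

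We first describe the families to which the induction applies, and their virtual classes. In Section \ref{stable} we show how to replace a target with triple points or corners by such a family.

\subsection{Notation for families}

\begin{definition}\label{family}
A {\em family} is a flat morphism $X\to B$ of quasi-projective schemes, with a divisor $D\subset X$, which \'etale locally has one of the following forms, where $x=(x_1,x_2)$:
\begin{enumerate}
\item[(i)] $X=B\times\AA^3$ with coordinates $z,x$, and $D$ is empty or $\{z=0\}$;
\item[(ii)] $X=\{zz'=\tau\}\subset B\times\AA^4$ with coordinates $z,z',x$ and $\tau\in\cO_B$, and $D$ is empty.
\end{enumerate}
We require the two branches along the {\em double locus} $E=\{z=z'=0\}$ to be globally ordered. Points outside $D\cup E$ are {\em interior}.
\end{definition}

A {\em cycle} is an effective $1$-cycle $C$ with proper support in a fiber. It is {\em predeformable} if no component lies in $D\cup E$, and its parts on the two sides of $E$ cut out the same zero-cycle on $E$. Predeformable cycles form a locally closed subset of a Chow variety, and $Z$ always denotes an open subset of it of finite type. We put $e=-\deg_C\omega_{X/B}(D)$. For a sequence $\mu$ of $\ell=\ell(\mu)$ positive integers let
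\[
Z_\mu=\Big\{(C,p_1,\dots,p_\ell)\ :\ C\in Z,\quad C\cdot D=\sum\mu_ip_i\Big\}.
\]
The same subscript denotes pull-back to $Z_\mu$ for anything mapping to $Z$.

\subsection{Virtual classes}

Suppose for the moment that $E$ is a disjoint union of pieces, on each of which $\tau$ is a fixed section of a line bundle on $B$. Expanding these pieces and $D$ as in \cite{Li1,LW} gives two moduli spaces. The space $\overline M_{g,\mu}$ parametrizes predeformable stable maps with ordered contact points and possibly disconnected domain, no connected component being contracted. The space $P_n$ parametrizes relative stable pairs with Euler characteristic $n$.

Let $\Gamma_\mu\subset\Hilb^{|\mu|}(D/B)\times_BD^\ell$ be the closure of the locus where the $p_i$ are distinct and the subscheme has length $\mu_i$ at $p_i$. With $y^2=-q$, put
\begin{align*}
\sG_\mu&=(-iu)^{e+\ell}\sum_g u^{2g-2}\,[\overline M_{g,\mu}]^\vir,\\
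\sP_\mu&=\frac{y^{-e-|\mu|}}{\prod\mu_i}\sum_n q^n\,\Gamma_\mu^![P_n]^\vir,
\end{align*}
both pushed forward to $Z_\mu$. These are the normalizations of \cite[Section 1.1]{PP}.

\begin{proposition}\label{formal}
These classes extend to all families, as operators from $A_k(B)$ to Laurent series with coefficients in $A_{k+e+\ell}(Z_\mu)$. For $\sT=\sG$ and $\sT=\sP$ the following hold.
\begin{enumerate}
\item $\sT$ commutes with proper push-forward, flat pull-back and Gysin maps on the base, and with restriction to open subsets of $X$.
\item The operator of $X_1\sqcup X_2$ is the composite of the operators of $X_1$ and $X_2$, in either order.
\item Let $E'$ be an open and closed part of $E$ on which $\tau=0$. Let $X^{\rm cut}$ be obtained by separating the branches along $E'$ and adding both copies of $E'$ to the boundary. Then $\sT_\mu(X)$ is the push-forward of
\[
\sum_\nu\frac{(-1)^{\ell(\nu)}\prod\nu_i}{\ell(\nu)!}\ \mathrm{diag}^!\ \sT_{\mu,\nu,\nu}(X^{\rm cut}).
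\]
\item Inserting $\PP^1$-bundles along $E$ or $D$, and extending cycles by fibers, does not change $\sT$.
\end{enumerate}
Moreover $\sG$ of $\PP^1\times\AA^2$, relative to two fibers, is the identity for the pairing in {\rm(3)}.
\end{proposition}

\begin{proof}
These properties are standard; we explain why they hold in this generality. Start with the situation above. Along an arc in $Z$ all curves lie in a subset of $X$ which is proper over the arc. The valuative arguments of \cite{Li1}, \cite[Theorem 2.2.1]{AF} and \cite{LW} take place near that subset, so both moduli spaces are proper over $Z$. Their obstruction theories relative to the stack of expansions come from $f^*T^{\log}$ and from the traceless part of $R\mathcal Hom(I^\bullet,I^\bullet)$, and these also live on the curve. The stack of expansions is flat of relative dimension zero over $B$. Thus virtual pull-back \cite{Man} defines the operators and gives (1).

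Expanding two disjoint divisors together rather than separately, or inserting bundles as in (4), changes the stack of expansions by the pull-back of a proper birational morphism. This preserves the pushed-forward classes and gives (2) and (4). Property (3) is the degeneration formula \cite{Li2,AF2,LW,MPT}. For pairs one also uses the decomposition of the diagonal by the $\Gamma_\mu$ in \cite{dCM}. That is an identity of cycles on $\Hilb\times_{\Sym}\Hilb$, so it holds for open surfaces and in families. For the last assertion see \cite{BP}.

For a general family it is enough to define $\sT[B]$ for $B$ integral, and we may do this on a modification of $B$. Make $B$ normal, and use (3) as a definition to reduce to a smooth generic fiber. Then make $B$ smooth and the image of $E$ a simple normal crossings divisor. Each $\tau$ is now locally the equation of one of finitely many divisors supported there. After blowing up strata these divisors are locally comparable, and we sort them as $\lambda_1\le\lambda_2\le\cdots$. Blowing up the ideals $(z,\lambda_i)$ with $\lambda_i\le\operatorname{div}\tau$ inserts $\PP^1$-bundles, and gives a family with the global parameters $\lambda_i-\lambda_{i-1}$. We use its class. Two choices give birational stacks of expansions, hence the same class.

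By \cite[Theorem 17.1]{Fulton}, compatibility with Gysin maps need only be checked for divisors. We may include the given divisor in the normal crossings divisor, and on each of its components the required identity is the degeneration formula. Properties (2)--(4) are inherited from the first case.
\end{proof}

Applying this to Borel constructions gives the same statements equivariantly for a torus.

\subsection{Stable cycles on expansions}\label{stable}

\begin{conv}\label{toroidal}
In this section $Y\to S$ is flat and quasi-projective, and $D_1,\dots,D_k$ are Cartier divisors on $Y$, possibly empty, with $k\ge2$. We allow two cases.

{\em Pairs:} $S$ is a point, $Y$ is a smooth projective threefold, and $\sum D_j$ has simple normal crossings.

{\em Degenerations:} $\sum D_j=\operatorname{div}(t^m)$ for a function $t$ on $S$. Near the intersections $D_i\cap D_j$, the scheme $Y$ is smooth over the pull-back of a simplicial toric variety over $\AA^1_t$, and the $D_j$ are multiples of its toric divisors. Elsewhere $Y\to S$ is a family, and we only consider cycles which are predeformable there.
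\end{conv}

An {\em expansion} is given by a polyhedral subdivision of $\RR^k_{\ge0}$ for a pair, and of the slice $\sum\xi_j=m\ord t$ for a degeneration. Vertices correspond to components, and edges to double or boundary divisors. We delete the strata corresponding to larger cells.

Choose a line bundle $\Lambda$ such that $\Lambda$ and all $\Lambda(-D_j)$ are ample. Let $C$ be a predeformable cycle of $\Lambda$-degree $d$ on an expansion. Give each edge as weight the intersection number of $C$ with its divisor, and let $\beta_v$ be the image in $Y$ of the part of $C$ at the vertex $v$. The weighted sum of the edge directions at $v$ is $(\beta_v\cdot D_j)_j$. Attach at $v$ a ray of weight $\beta_v\cdot\Lambda(-D_j)$ in the $j$-th coordinate direction for each $j$, and a ray of weight $\beta_v\cdot\Lambda$ in the direction $(-1,\dots,-1)$. We get a balanced weighted graph $\Gamma(C)\subset\RR^k$, with weight $d$ at infinity in each of these $k+1$ directions. Every $v$ with $\beta_v\ne0$ is a true vertex of it.

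The following is a version for cycles of the construction in \cite{MR1}.

\begin{proposition}\label{stablecycles}
Fix $d$. There are a quasi-affine toric variety $U$ with torus $\TT$, a monomial $h:U\to\AA^1$, a family of expansions $X'\to B'=S\times_{\AA^1}U$ equivariant for $\TT_0=\ker h$, and an invariant open set $Z'$ of predeformable cycles on $X'$, such that $[Z'/\TT_0]$ is a Deligne--Mumford stack, proper over the space of cycles of degree $d$ on $Y/S$. For a pair we take $t=h=1$. For a degeneration nothing is changed over $t\neq0$.
\end{proposition}

\begin{proof}
{\sc Step 1}: construction. Balanced graphs with the given weights at infinity have finitely many combinatorial types \cite[Proposition 2.1]{NS}. Such a graph is determined by finitely many general projections to planes, and each projection by the coefficients of a tropical polynomial. These graphs therefore form the support of a rational fan. For a degeneration we take the product with a ray, whose coordinate $\ord t$ defines $h$.

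Choose a projective subdivision of the product of this fan with $\RR^k$, in which the universal graph and the orthant, or its slice, are subcomplexes. By the toric case of \cite{AK}, after refining the fan and its lattices we may assume that the fan is simplicial and that the resulting toric family is flat with reduced fibers. Let $U$ be the Cox space of the fan, and $X'$ the induced family of expansions.

A point $p$ of the fan gives both a graph $\Gamma_p$ and an expansion. Call a cycle $C$ over the orbit of a cone {\em stable} if $\Gamma(C)=\Gamma_p$ for $p$ in the interior of that cone. This is an equality of weights on $1$-cells, so it does not depend on $p$. It passes to faces, since weights and degrees add when cells merge. Hence stable cycles form an open set $Z'$. Their degrees on all components are bounded, so $Z'$ is of finite type. For a degeneration, stable cycles with $t\ne0$ lie over the open orbit.

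{\sc Step 2}: the valuative criterion, when the generic point lies over the open orbit. After a finite extension, choose a semistable model of the normalized curve which maps to $Y$. Its dual graph maps to $\RR^k$. The image is a weighted graph, with a curve class at finitely many points, and we add rays as above. As in \cite{NS,MR1}, the limit of the cycle in an expansion avoids the deleted strata exactly when this image lies in the $1$-skeleton. A component of the model lying over the interior of an edge is then contracted exactly when its class in $Y$ is zero. So the limit is predeformable if and only if the image lies in the $1$-skeleton and all points with nonzero class are vertices, and in that case the graph just constructed is $\Gamma$ of the limit. Thus exactly one point of the fan gives a stable limit, and it determines the unique extension.

{\sc Step 3}: the generic point lies over the orbit of a cone $\rho$. After a finite extension the expansion is pulled back from $S$. Apply Step 2 to each of its components, regarded as a toroidal pair. We get a weighted graph in the star of each vertex. The unbounded edges of neighboring graphs match, because they record the same zero-cycle on a double divisor. Take $p$ in the interior of $\rho$, shrink these graphs by a small $\epsilon$, place them at the vertices, and add the rays. The result is $\Gamma_{p+\epsilon p'}$ for a unique vector $p'$ in the star of $\rho$. Extensions of the generic point to $[B'/\TT_0]$ correspond to such vectors, those fixing $\ord t$ in the case of a degeneration. By Step 2, only $p'$ gives a stable limit.

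Finally, the stabilizers are proper and affine, hence finite.
\end{proof}

\section{Degenerating the points of largest multiplicity}

We now measure how singular a predeformable cycle is, and construct a degeneration which preserves this measure and makes the worst points conical.

\subsection{Notation for multiplicities}

Let $m_p(C)$ be the multiplicity of $C$ at $p$ if $p$ is interior, and its order of contact with $D$ or $E$ otherwise. Choose coordinates as in Definition \ref{family}, with $z$ general if $p$ is interior. Near $p$, forgetting $x$ presents $C$ and every nearby cycle as a cover of degree $m_p(C)$ of a smooth or nodal curve. The values $x^{(i)}$ of $x$ on a fiber of this cover are the {\em sheets}. Their symmetric functions are holomorphic, also as functions of the cycle. In particular $m_p(C)$ is upper semicontinuous.

Fix $M\ge1$ and consider cycles with $m_p\le M$ everywhere. The {\em core} of $C$ is the set where $m_p=M$. It consists of a nodal curve, the {\em core curve}, and finitely many isolated points. Near a core point let $\bar x$ be the mean of the sheets, and let $e_j$ be the $j$-th elementary symmetric tensor in the vectors $x^{(i)}-\bar x$.

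An {\em end} is a branch of the base curve at a core point, on which the sheets do not all coincide. Its {\em slope} is
\[
a=\min_j\ (\ord_z e_j)/j\ \in\ \tfrac1{M!}\mathbb Z_{>0}.
\]
Equivalently, $a$ is the largest number such that the ideal of some smooth curve germ transverse to $\{z=0\}$ has order at least $a\ord z$ on every branch of $C$. So it does not depend on coordinates. An interior end has $a\ge1$. A point of $E$ may carry one or two ends.

Fix a line bundle $L$ on $X$, and consider only cycles such that $L$ is positive on each component of the core curve. This is an open condition.

\begin{definition}
The {\em complexity} of $C$ is the lexicographically ordered tuple
\[
(\deg_L(\text{core curve}),\ n_E,\ n_D,\ \sigma,\ \sigma-n_0).
\]
Here $n_E$ is the number of points of $E$ carrying an end, $n_D$ and $n_0$ are the numbers of isolated core points on $D$ and in the interior, and $\sigma$ is the sum of all slopes.
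\end{definition}

The entries lie in $\frac1{M!}\mathbb N$, so complexities are well ordered. The complexity is zero exactly when the core is empty.

\begin{lemma}\label{usc}
Complexity is upper semicontinuous. Where it is constant, the core curve and the ends vary continuously and the slopes are locally constant.
\end{lemma}

\begin{proof}
The core curves of nearby cycles converge to part of the core curve of $C$. So the first entry can only drop, and if it is constant they converge to all of it. Assume this. Two core points on $D\cup E$ cannot collide, as the contact order would exceed $M$. Hence $n_E$ and $n_D$ can only drop, and if they are constant these points persist.

Assume this too, and consider an end of slope $a$. Some $e_j$ vanishes there to order exactly $ja$. A nearby end of slope $a'$ on the same branch is a zero of $e_j$ of order at least $ja'$. So the nearby slopes add up to at most $a$. If $\sigma$ is constant, no end disappears, so $n_0$ can only grow. If $n_0$ is also constant, no end splits.
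\end{proof}

\subsection{The degeneration}\label{degeneration}

\begin{conv}
In the rest of this section $B$ is integral, all cycles in $Z$ have complexity at most $\fc\neq0$, and $W\subset Z$ is the closed set where it equals $\fc$. Choose $N>0$ such that $w=N/a$ is an integer for every slope $a$ occurring on $W$. The group $G=\GG_m$ scales the coordinate $t$ on $\AA^1$.
\end{conv}

For $C\in W$, give $x-\bar x$ weight $N$. Give the coordinate $z$ weight $w$ on an end, and weight $0$ on any other branch; the weight of $z'$ is called $w'$. The monomials of weight at least $k$ generate an ideal $F^k(C)$, which we extend by the unit ideal away from the core. This filtration is independent of coordinates. Indeed, at an end the ideal $(x-\bar x,z^{\lceil a\rceil})$ consists of the functions of order at least $a\ord z$ on all branches of $C$. By Lemma \ref{usc} the subschemes $V(F^k(C))$ are flat over $W$.

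We want to blow up this filtration. Since it depends on $C$, we add its generators to the base. Embed $X$ in $B\times\PP^n$, let $k_0$ bound all the weights, and let $P$ be the space of forms of degree $l\gg0$. The forms vanishing on $V(F^k(C))$ make up a subbundle $F^kP$ over $W$, and $\gr^jP=H^0(\gr^jF(C)\otimes\cO(l))$ for $j<k_0$. For $r\gg0$ put
\[
A=\bigoplus_{k=1}^{k_0}P^{\oplus r}.
\]
A point $f=(f^{(k)})\in A$ defines a multiplicative filtration $\cF(f)$ on $X\times\AA^1$, generated by $t$ in weight $1$ and by the members of $f^{(k)}$ in weight $k$.

Let $\bA$ be the vector bundle on $W\times\AA^1$ whose sections are the $f$ with $f^{(k)}\in\sum_{j\le k}t^{k-j}(F^jP)^{\oplus r}$. Over $t\ne0$ it is $W\times A\times\GG_m$. Over $t=0$ it is the sum of its $G$-fixed and moving parts
\[
\bF=\bigoplus_k(F^kP)^{\oplus r},\qquad \bM=\bigoplus_k\bigoplus_{j<k}(\gr^jP)^{\oplus r}.
\]
Remove from $\bF$ the points where some $f^{(k)}$ fails to generate the ideal of $V(F^k(C))$ in $\PP^n$, and remove their preimage from $\bA$. The codimension of this locus tends to infinity with $r$, so its removal does not affect Chow groups in the codimensions we use.

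Let $S\to B\times A\times\AA^1$ be a morphism such that $t$ is a nonzerodivisor on $S$. Call $\cF(f)$ {\em standard} over $S$ if, near its center $V(\cF^1)$, it is the filtration by weights of monomials in $t$ and suitable coordinates as above, with $t^{w+w'}\mid\tau$; and if over each point with $t=0$ the center is proper and, with the slopes $N/w$, has complexity $\fc$. By Nakayama's lemma $\cF(f)$ is standard over $\bA$.

\begin{lemma}\label{base}
Over an open subset of $B\times A\times\AA^1$ containing $\{t\ne0\}$ and the image of $\bA$, there is a universal scheme $\tB$ over which $\cF(f)$ is standard. It is integral and affine over that subset, and equals $B\times A\times\GG_m$ where $t\neq0$.
\end{lemma}

\begin{proof}
Work near the image of a point of $\bF$, and cover the core by finitely many charts. In each, choose $x_1,x_2$ among the members of $f^{(N)}$. At an interior end choose $z$ among the members of $f^{(w)}$. We claim that $\cF(f)$ is standard if and only if
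\begin{equation}\label{divisible}
t^{w+w'}\mid\tau,\qquad t^{k-j}\mid c
\end{equation}
for every coefficient $c$ of a monomial of weight $j<k$ in a member of $f^{(k)}$.

These conditions say that $\cF(f)$ is contained in the monomial filtration, and Nakayama's lemma then gives equality. Conversely, suppose that $\cF(f)$ is standard. Its center lies in $\{x=0\}$. The first three entries of $\fc$ force the center to contain all of $\{x=0\}$ along the core curve, as well as the core points on $D\cup E$. On the branch of an end, some member of $f^{(w)}$ has only one zero, which is simple. So this branch carries at most one end, of slope at most $N/w$, and the value of $\sigma$ forces equality. Our coordinates therefore have the right weights and generate the filtration, which gives \eqref{divisible}.

Locally $\tB$ is obtained by adjoining the quotients in \eqref{divisible} inside $\cO[t^{-1}]$. The coefficients can be computed in completions along \'etale sections, so they are algebraic, and finitely many suffice. The local pieces glue by the universal property.
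\end{proof}

The fixed locus $T=\tB^G$ is where $t$ and all these quotients vanish. It embeds in $B\times A$.

Let $\tX\to\tB$ be the union of the following open subsets of the weighted blow-up of $\cF(f)$:
\begin{itemize}
\item the complement of the center;
\item the $t$-chart, with coordinates $z/t^w$, $z'/t^{w'}$, $x/t^N$;
\item the $z$-charts at the ends.
\end{itemize}
A fiber over $t=0$ has an {\em outer} part, birational to the fiber of $X$, and an {\em inner} part lying over the center. Over $T$ the inner part consists of the normal bundle of the core curve, and of one {\em bubble} for each end, which partially compactifies a weighted $\AA^3$.

Let $b$ be the denominator of $a$. The $z$-chart is the quotient of
\[
\{ss'=t^{w/b}\}\times\AA^2_{\hat x},\qquad z=s^b,\quad x=s^{ab}\hat x,
\]
by the $b$-th roots of unity, acting on $(s,s',\hat x)$ with weights $(1,-1,\kappa)$, where $\kappa=b(\lceil a\rceil-a)$. So $\tX\to\tB$ is a family, except at the points $s=s'=\hat x=0$ with $b>1$. We call these {\em twisted points}. We allow cycles through them, and define predeformability and contact order there on the cover.

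\begin{proposition}\label{stratum}
The cycles of $W$ extend to an equivariant map $\iota$ from $\bA$ to the space of predeformable cycles on $\tX$. There is an invariant open set $\tZ$ of such cycles, equal to $Z\times A\times\GG_m$ where $t\ne0$, such that:
\begin{enumerate}
\item the complexity is at most $\fc$ on $\tZ$, and the contact orders between the inner and outer parts are less than $M$;
\item $\iota$ is a finite bijection onto the locus of complexity $\fc$;
\item $\iota(\bF)$ is open and closed in $\tZ^G$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\sc Step 1}: the limit. Use coordinates with $\bar x=0$. At an end the tensors $e_j/t^{jN}$ are regular in the $t$-chart, and the $e_j/z^{ja}$ are regular in the $z$-chart. So the cycles extend. The inner part of the limit is $M$ times the zero section over the core curve, together with a {\em cone} in each bubble, obtained by keeping the terms of order exactly $ja$ in the $e_j$. A cone is a sum of weighted orbits which meet only at its vertex. It has slope $a$ there, so none of these orbits has multiplicity $M$. Thus the limit has complexity $\fc$, and (1) holds near it by Lemma \ref{usc}.

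{\sc Step 2}: bijectivity. Let $\tC$ be a cycle of complexity $\fc$ over $t=0$, close to the image of $\iota$, and let $C$ be its image in $X$. By Lemma \ref{usc} the core of $\tC$ has the shape just described. So $C$ has multiplicity $M$ along the center of $\cF(f)$, and at each end it has $M$ sheets on which $x/z^a$ is bounded. Hence $C\in W$, and $F(C)$ is the filtration generated by $f$.

In a bubble put $\zeta=z/t^w$. The mean of the sheets of $\tC$ is a polynomial in $\zeta$ of degree at most $a$. Its tensor $e_j$ has degree at most $ja$, and vanishes to order at least $ja$ at the core point $\zeta_0$. So $e_j$ is a multiple of $(\zeta-\zeta_0)^{ja}$. Now give weight $w$ to $\zeta-\zeta_0$, and weight $N$ to $x/t^N$ minus its mean. This grades the functions on the inner part, independently of coordinates. The grading identifies the $t$-chart with $\Spec\gr F(C)$, and the inner part of $\tC$ with that in Step 1.

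Decompose $f^{(k)}/t^k$ into homogeneous parts. Those of degree $j<k$ lie in $\gr^jP$, and together they give a point of $\bM$. The functions $f^{(k)}/t^k$ determine the quotients $c/t^{k-j}$, and $\tau/t^{w+w'}$ vanishes at the ends. So we have found the unique point of $\bA$ mapping to $\tC$. Removing an invariant closed subset of the fiber $t=0$, we obtain $\tZ$ satisfying (1), with $\iota$ bijective onto the locus of complexity $\fc$.

{\sc Step 3}: finiteness. Since $t\ne0$ is dense in $\bA$, it is enough to lift an arc in $\tZ$ whose generic point lies in the image of $\iota$ and has $t\ne0$. The arc projects to $W$. Along it the sheets and the core points stay bounded in the charts of $\tX$. Hence $\bar x$ lies in $\cF^N(f)$, and the $z$-coordinate of an interior core point is divisible by $t^w$. So $\cF^k(f)=\sum t^{k-j}F^j(C)$ along the arc, which says that $f$ is a section of $\bA$.

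{\sc Step 4}: a $G$-fixed cycle near $\iota(\bF)$ lies over $T$, and its inner part consists of $M$ times the zero section and of cones. It therefore has complexity $\fc$. This gives (3).
\end{proof}

\subsection{Twisted points}\label{twisted}

At a twisted point the eigenfunctions of weight $\kappa$ generate the ideal $(\hat x_1,\hat x_2,s^\kappa,s'^{\,b-\kappa})$. Blow it up, normalize in the toric sense, and take the quotient. This produces a degeneration as in Convention \ref{toroidal}, with three divisors: the outer part, the inner part, and the exceptional divisor.

The corresponding slice is a triangle. We draw it in the plane of orders $(\xi,\eta)$ of $(z,x)$, with $\ord t=1$. Its {\em lower edge} joins the outer vertex $(0,0)$ to the inner vertex $(w,N)$. Its {\em outer side} leaves $(0,0)$ with slope $\lceil a\rceil$, and its {\em inner side} arrives at $(w,N)$ with slope $\lceil a\rceil-1$. Vertices on these two sides give components which meet the axis $x=0$.

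Apply Proposition \ref{stablecycles}, and restrict to the preimage of $\tZ$. We obtain a family $X'\to B'=\tB\times_{\AA^1}U$ and a set of cycles $Z'$, with $[Z'/\TT_0]$ proper over $\tZ$. The whole torus $\TT$ acts on them, through $h:\TT\to G$ on $\tB$.

\begin{lemma}\label{noworse}
A cycle in $Z'$ has multiplicities at most $M$, and has the same complexity as its image in $\tZ$.
\end{lemma}

\begin{proof}
Away from the twisted points only fibers have been added. Suppose that $m<M$ sheets pass through a twisted point. We show that all multiplicities above it are at most $m$. Replace $x$ by $x/z^{\lceil a\rceil-1}$, so that the two sides have slopes $1$ and $0$.

Above each $\xi\in[0,w]$ the graph of the cycle has $m$ sheets, at heights $\eta_1(\xi)\le\dots\le\eta_m(\xi)$. At a vertex other than the inner and outer ones, the weighted sum of the edge directions is $(0,-d)$. Here $d\ge0$ is the number of zeros on that component of a general coordinate function $x_1$, taken affine-linear if the component meets the axis. Therefore
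\[
\phi(\xi,\eta)=\sum_{i=1}^m\min(\eta,\eta_i(\xi))
\]
is concave, and so is each $\eta_1+\dots+\eta_j$. The latter function is at most $j$ times the height of the two sides, with equality at $\xi=0$ and $\xi=w$. Its slopes thus lie in $[0,j]$. So the gradients of $\phi$ lie in the standard lattice triangle of side $m$.

The contact order along an edge is bounded by the lattice length of a segment in this triangle, hence by $m$. The part of the cycle on a new component is mapped finitely by $(z,x_1)$ to a plane curve whose Newton polygon fits in the triangle. That curve has degree at most $m$, which bounds the interior multiplicities.
\end{proof}

\section{The correspondence}

\subsection{Notation and background}

Put $y=e^{iu/2}$. For a vector space $V$, a rational function of $y$ with values in $V$ can be expanded in $y$ or in $u$. Define
\[
\cQ(V)=\big(V((y))\oplus V((u))\big)\big/\big(V\otimes\CC(y)\big).
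\]
This is an exact functor. For $\gamma\in A_*(B)$ let $\Delta\gamma\in\cQ(A_*(Z_\mu))$ be the class of $(\sP_\mu\gamma,\sG_\mu\gamma)$. Thus $\Delta\gamma=0$ means that the two series are expansions of one rational function. By exactness we can treat $\Delta\gamma$ like a Chow class: if it vanishes on an open set, it comes from the complement. We write $\Delta=0$ if it vanishes for all $\mu$ and $\gamma$, after any base change.

Parts (2) and (3) of Proposition \ref{formal} have the following consequence.
\begin{enumerate}
\item[$(*)$] If $X$ is cut into $X_1$ and $X_2$, with $\Delta\gamma=0$ for $X_1$ and $\Delta=0$ for $X_2$, then $\Delta\gamma=0$ for $X$.
\end{enumerate}

Let $\hbar$ be the equivariant parameter of $G$. A {\em localized} class is an equivariant class with $\hbar$ inverted. By the localization theorem \cite{Brion} it is a sum of terms $\gamma_i\hbar^i$, with $\gamma_i$ on the fixed locus. The {\em dimension} of such a term is that of $\gamma_i$.

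We use two known cases of the theorem stated in the introduction:
\begin{enumerate}
\item[(K1)] its equivariant form for curves of degree one in a rank two bundle over a smooth projective curve, relative to fibers (\cite{BP}, \cite{OP}, \cite[Section 5]{MPT});
\item[(K2)] the case of $(\PP^1)^3$ relative to one fiber of a projection to $\PP^1$, which is contained in \cite[Theorem 2]{PP}.
\end{enumerate}

\subsection{Statement and proof}

\begin{theorem}\label{main}
For every family and every $Z$ we have $\Delta=0$. That is, for all $\mu$ and all $\gamma\in A_*(B)$, the series $\sP_\mu\gamma$ is a rational function with values in $A_*(Z_\mu)$, and it equals $\sG_\mu\gamma$ under $y=e^{iu/2}$.
\end{theorem}

We argue by induction on the bound $M$ for multiplicities, starting from the empty cycle. For fixed $M$ we make two passes. In the first we allow only cycles for which every connected component of the core curve carries an end or meets $D$. This condition is open, and is preserved by the constructions of Section 2 and by cutting. In the second pass we allow all cycles.

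Each pass is an induction on complexity, over all families and all $L$. So we fix $\fc$, and assume that $\Delta=0$ on sets of allowed cycles of smaller complexity. This then also holds equivariantly. We begin with two model cases.

\begin{lemma}\label{localcurve}
Let $\cN$ be a rank two bundle on a family $\cC\to B$ of connected nodal marked curves. Consider cycles of degree $M$ over $\cC$ in its total space, relative to the fibers at the markings. Suppose that $\cC$ carries a relatively ample $L$ whose degree is at most the first entry of $\fc$, and, in the first pass, that there is a marking. Then $\Delta=0$ after localization with respect to the scaling of $\cN$.
\end{lemma}

\begin{proof}
{\sc Case 1:} $M=1$. Take $B$ integral, and represent $R\pi_*\cN$ by vector bundles $V^0\to V^1$. Over the total space of $V^1$ there is a canonical $\cN$-torsor. Its space of sections is $V^0$, which is irreducible of the expected dimension. So each of $\sP$ and $\sG$ is a scalar series times $[V^0]$. The scalars can be computed over one point of $B$, and do not change under deformation. We may thus smooth the curve, and then they agree by (K1). Now restrict to the zero section of $V^1$.

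{\sc Case 2:} $M\ge2$ and there is a marking $p$. For $\cN(kp)$ the induction hypothesis shows that $\Delta$ is supported on the cycles which are $M$ times a section. These have relative dimension at most $2k+O(1)$, whereas $e=2Mk+O(1)$. So $\Delta=0$ for $k\gg0$.

Degenerate $\cC$ to the normal cone of $p$. Then $\cN(kp)$ degenerates to the union of $\cN$ and the tube $\cN|_p\otimes\cO_{\PP^1}(k)$, which has two boundary fibers. Localized classes are constant in this degeneration. The same dimension count gives $\Delta=0$ for the tube. The tube depends only on the bundles $\cN|_p$ and $\omega|_p$, so it can be computed over a product of Grassmannians. Hence both theories attach to it the same matrix $R$, with entries polynomial in Chern classes over $\CC(y)[\hbar^{\pm1}]$. Gluing gives $\Delta(\cN)\cdot R=0$.

Over a point $R$ is invertible, since on the side of maps its product with the tube of degree $-k$ is the trivial tube. Chern classes are nilpotent, so $R$ is invertible over $B$.

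{\sc Case 3:} there is no marking, so we are in the second pass. It is enough to work after the proper surjective base change $\cC\to B$. Inserting a $\PP^1$ where the tautological section meets a node is harmless by Proposition \ref{formal}(4). Degenerating to the normal cone of the section then cuts the family into two marked ones, to which the first pass applies.
\end{proof}

\begin{lemma}\label{tangent}
Let $M\ge2$. Consider a family of bubbles attached to boundary ends of slope $1/M$, with the twisted points removed and with boundary $\{z=0\}$ together with the divisor at infinity. Then $\Delta=0$ on the set of irreducible curves meeting the divisor at infinity once.
\end{lemma}

\begin{proof}
On these curves $x$ is linear and $z$ has degree $M$ in an affine parameter, and $e=2$. By induction $\Delta$ is supported where $z$ has a single root. This locus is smooth over the base, with connected fibers of dimension $4$. So $\Delta$ vanishes unless $\mu=(M,1)$, and in that case we must compare two universal scalar series.

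Consider $(\PP^1)^3$ with coordinates $(x_1,x_2,z)$, relative to $z=0$, and curves of degree $(1,0,M)$. Impose contact of order $M$ at the origin, and incidence with $M+1$ general lines parallel to the $x_2$-axis. A curve whose component of degree one in $x_1$ lies in the boundary meets at most $M$ of these lines. Any other curve is a multiple of the $z$-axis plus one irreducible component. If that component has degree $M'$ in $z$, it meets at most $M'+1$ of the lines. So there is exactly one solution, a smooth curve $x_1^M=z\,g(x_1)$, $x_2=0$.

Near this curve $Z_{(M)}$ is irreducible of the expected dimension $M+3$. By (K2), its two scalar coefficients agree. Now degenerate by the weighted blow-up at the point of tangency. The curve breaks into a curve in the bubble and a smooth transverse outer curve, and the space of these broken curves is again irreducible of the expected dimension. By gluing, each coefficient is the product of those of the two pieces, up to a common nonzero rational factor. The outer coefficients are nonzero, and they agree by the case of multiplicity one. Hence so do the coefficients of the bubble.
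\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $B$ is integral and that the complexity is at most $\fc$ on $Z$. We must show that $\Delta[B]=0$. We use the notation of Sections \ref{degeneration} and \ref{twisted}.

{\sc Step 1}: reduction to the special fiber. Apply $\Delta$ for the family $X'$ to $[B']$, equivariantly for $\TT$. By Lemma \ref{noworse}, Proposition \ref{stratum} and induction, the result vanishes away from the preimage of $\iota(\bA)$. So its push-forward to $\tZ_\mu$ is $\iota_*\tilde\theta$, for a $G$-equivariant class $\tilde\theta$ on $\bA_\mu$. Nonequivariantly, $\tilde\theta$ is the pull-back of a class $\theta$ on $W_\mu$ of dimension $\dim B+e+\ell$. Restricting to $t\ne0$ shows that $\theta$ pushes forward to $\Delta[B]$. We will prove that $\theta=0$.

The restriction of $\tilde\theta$ to $t=0$ is a polynomial in $\hbar$ with coefficients on $\bF_\mu$, whose constant term is the pull-back of $\theta$. By Proposition \ref{stratum}(3), this polynomial is $c_{\rm top}(\bM)$ times the component on $\bF_\mu$ of the localized class of the special fiber. Multiplication by a Chern class does not raise dimensions. It therefore suffices to prove:
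\begin{enumerate}
\item[$(\dagger)$] every term of the localized class of the special fiber on $\bF_\mu$ has dimension less than $\dim B+e+\ell+\rk\bF$.
\end{enumerate}
We treat one connected component of $\bF$ at a time.

{\sc Step 2}: localization on $Z'$. Since $\TT_0$ has finite stabilizers on $Z'$, the localized class is a sum over the one-dimensional subtori $H\subset\TT$ which map onto $G$ and have fixed points. The $H$-summand is obtained by inverting the characters which are nontrivial on $H$. After this, the class of $\{t=0\}\subset B'$ is a combination of classes of invariant subvarieties $S\subset(B')^H$, with coefficients which do not raise dimensions. Each $S$ lies over $T$, so $\dim[S/\TT_0]\le\dim T$. It remains to study $\Delta[S]$ near the $H$-fixed cycles.

{\sc Step 3}: the cases in which we can cut. Over $T$ we have $\tau/t^{w+w'}=0$ at every point of $E$ carrying an end, so the family can be cut there.

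If the core curve is not empty, choose a connected component of it after a finite \'etale base change, and cut off its normal bundle. Lemma \ref{localcurve} applies to this piece, and the rest has smaller complexity. By $(*)$ the localized class $\Delta[S]$ vanishes. If the core curve is empty but $n_E>0$, cutting lowers the complexity, so $\Delta[S]=0$. If there is a boundary end of slope $1/M$, its cone is a reduced curve avoiding the twisted point. We cut off its bubble, and use Lemma \ref{tangent}, Proposition \ref{formal}(4) and $(*)$.

{\sc Step 4}: the fixed cycles in the remaining case. Now $M\geq 2$, and the core consists of interior points and of boundary points of slope $a>1/M$. We prove $(\dagger)$ for $\sP$ and $\sG$ separately.

Call a component of a fiber of $X'$ over $S$ {\em static} if $H$ acts trivially on it, and {\em moving} otherwise. The outer components are static and the bubbles are moving. Between a static and a moving component $\tau$ has nonzero weight, so it vanishes on $S$. We cut along all these double divisors.

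Over a core point, $H$ acts on the component at a vertex of the triangle through a vector in the $(\xi,\eta)$-plane. This vector is the velocity of the vertex when the point of the fan moves in the direction of $H$. It is parallel to the lower edge for vertices on that edge, parallel to the outer side for vertices on that side, and transverse to the inner side for vertices on that side. (For integral $a$ there is only the lower edge, and the inner side means the inner vertex.)

An invariant curve in a moving component is an orbit closure or the axis. Orbit closures in adjacent moving components continue one another, and form {\em chains} along straight segments. A chain stops either at a static component, or on the inner side, where it converges to the axis. So every chain reaches a static component, and is determined by the point where it does. A fixed cycle on the moving part is determined by its chains up to finitely many choices.

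Suppose that over the core point $p$ there are $n_p$ distinct chains which reach the static part once, and $n'_p$ which reach it twice. Let $e_p$ and $\ell_p$ be the contributions of the moving part over $p$ to $e$ and $\ell$. In the term $\nu$ of the gluing formula, the static part produces classes of dimension at most
\[
\dim T+e+\ell-\sum(e_p+\ell_p)+\ell(\nu).
\]
Applying the operator of the moving part and localizing adds at most $2\sum(n_p+n_p')$, since each chain has two parameters. The diagonal subtracts $2\ell(\nu)$, and $\ell(\nu)\ge\sum(n_p+2n'_p)$. So all terms have dimension at most
\[
\dim T+e+\ell-\sum(e_p+\ell_p-n_p).
\]

A point of $T$ consists of a point of $B$, a filtration, and generators of the filtration. At $p$ the filtration depends on $r_p$ parameters: the jet of $\bar x$ gives $r_p=2\lceil a\rceil$ on $D$, and in the interior the position of $p$ gives one more. So $\dim T\le\dim B+\rk\bF+\sum r_p$, and it remains to show that
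\[
g_p:=e_p+\ell_p-n_p-r_p>0 .
\]

{\sc Step 5}: the inequality. Let the $n_p$ chains have multiplicities $m_i$ and primitive directions $(\xi_i,\eta_i)$, pointing toward the inner side. Then $\eta_i\ge(\lceil a\rceil-1)\xi_i+1$. At least one of them runs along the lower edge, since the cone is not a multiple of the axis.

Counting zeros and poles of $z$ on the moving part gives $\sum m_i\xi_i=M$; the other $n'_p$ chains contribute nothing. Counting those of $d\log z\wedge dx_1\wedge dx_2$ gives $e_p=2\sum m_i\eta_i$ if $p\in D$. For interior $p$ we use $dz\wedge dx_1\wedge dx_2$, and get $e_p=2\sum m_i\eta_i+M$.

If $p\in D$, then $\ell_p\ge1$ and
\[
g_p\ge2(\lceil a\rceil-1)(M-1)+n_p+\ell_p-2\ge0 .
\]
If $g_p=0$, then $\lceil a\rceil=n_p=m_1=\eta_1=1$. Then $\xi_1=M$ and $a=1/M$, which we have excluded. If $p$ is interior, then
\[
g_p\ge2(\lceil a\rceil-1)(M-1)+n_p+M-3 .
\]
This is positive when $a>1$. When $a=1$ the cone contains at least two distinct lines, so $n_p\ge2$ and it is again positive. This proves $(\dagger)$, and the theorem.
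\end{proof}

The proof used only Proposition \ref{formal}, and the values of the two theories on smooth transverse curves and on the curves $z=x_1^M$. It therefore shows equally that any two theories with those formal properties which agree on these curves agree everywhere.

\begin{corollary}
For every pair or degeneration as in Convention \ref{toroidal}, the logarithmic virtual classes of stable maps and stable pairs correspond in the Chow groups of $[Z'_\mu/\TT_0]$. In particular, the theorem of the introduction holds.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}, equivariantly for $\TT_0$, to the family of Proposition \ref{stablecycles}. The moduli spaces of \cite{MR1,MR2} parametrize the same transverse maps and pairs as ours, with the same obstruction theories relative to a toric stack of expansions. Only the polyhedral structure of that stack differs. Passing to a common refinement changes it birationally, so the virtual classes agree under push-forward.

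For a pair, $[Z'_\mu/\TT_0]$ is proper. After refining the fan it maps to the blow-up of the evaluation space on which $\delta$ is given. On either moduli space, the integral of $\tau_0(\gamma_1)\cdots\tau_0(\gamma_n)$ over a subvariety is the integral of $\gamma_1\times\dots\times\gamma_n$ over the $n$-th fiber power of the universal cycle on that subvariety. Hence both series are obtained by applying one linear functional to $\sP_\mu$ and $\sG_\mu$. Since $e=d_\beta-|\mu|$, the prefactors are the stated ones.
\end{proof}

\end{document}
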